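\documentclass{amsart}
\usepackage{amssymb,amsmath,hyperref}
\usepackage[top=1in,bottom=1in,left=1.3in,right=1.3in]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{definition}{Definition}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\numberwithin{equation}{section}

\newcommand{\dd}{i\partial\bar{\partial}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Sk}{\mathrm{Sk}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cL}{\mathcal{L}}

\title[Complete log Calabi-Yau metrics]{Complete Calabi-Yau metrics on affine log Calabi-Yau pairs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We give an algebraic condition under which an affine log Calabi-Yau manifold carries a complete Calabi-Yau metric, possibly with cone singularities along a divisor that extends to infinity. The condition is read off from the essential skeleton. It does not ask the boundary components to be ample, and it does not restrict their number or their intersections. As a consequence we solve the Tian-Yau problem for a family of Fano manifolds with \emph{maximal} boundary in every dimension, and for a class of divisors with big components. We also obtain conical metrics on $\C^n$, among them those predicted by de Borbon and Spotti, and smooth metrics on the Markov-Hurwitz hypersurfaces.
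\end{abstract}

\maketitle

\section{Introduction}\label{introsect}

Let $M$ be a smooth affine variety of dimension $n$ with a nowhere vanishing algebraic $n$-form $\Omega$. Let $E=\cup_jE_j$ be a simple normal crossing divisor, possibly empty, where $E_j$ is the divisor of a regular function $F_j$. Given $0<\beta_j<1$, we look for complete K\"ahler metrics on $M$, with cone angle $2\pi\beta_j$ along $E_j$, that solve
\begin{equation}\label{CY}
\omega^n=\mu:=\prod_j|F_j|^{2\beta_j-2}\; i^{n^2}\Omega\wedge\overline{\Omega}.
\end{equation}

Choose a smooth projective compactification $X$ with boundary $B=\cup_{i\in I}B_i$. We arrange that $B\cup\overline{E}$ has simple normal crossings, that the intersections of the $B_i$ are connected, and that some $L=\sum b_iB_i$ with $b_i>0$ is ample. Set $x_i=-\log|s_i|^2$ and $t=\sum b_ix_i$, where $s_i$ defines $B_i$. The Hermitian metrics are chosen so that $t\geq1$ and $\omega_X=\dd t$ is a K\"ahler form on $X$. Near a general point of $B_i$ the measure $\mu$ is $|s_i|^{2a_i-2}$ times a volume form, for some $a_i\in\R$.

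Let $\Sigma\subset\R_{\geq0}^I$ be the union of the orthants $\R^J_{\geq0}$ for which $\cap_{i\in J}B_i\neq\emptyset$. We also write $t=\sum b_iv_i$ on $\Sigma$. The \emph{essential skeleton} $\Sk\subset\Sigma$ is the union of those orthants with $a_i=0$ for all $i\in J$. A regular function $f\neq0$ has a Laurent expansion $\sum c_\gamma z^\gamma$ in adapted coordinates at any point of $\cap_{i\in J}B_i$, and we put
\[
\hat f(v)=\max_{c_\gamma\neq0}\Big(-\sum_{i\in J}v_i\gamma_i\Big)\quad\text{for } v\in\R^J_{\geq0},\qquad\qquad \deg f=\max_{\Sigma\setminus0}\hat f/t .
\]
Thus $-\hat f(v)$ is the value on $f$ of the monomial valuation with weights $v$.

\begin{definition}\label{logCY}
The pair $(M,\mu)$ is log Calabi-Yau if all $a_i\geq0$, the skeleton has pure dimension $k\geq1$, and there is $C$ such that
\begin{equation}\label{filling}
\deg f\leq C\max_{\Sk\setminus0}\hat f/t\qquad\text{for all } f .
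\end{equation}
\end{definition}

The basic example is the complement of a simple normal crossing anticanonical divisor in a Fano manifold. In that case $\Sk=\Sigma$.

Let $\cP$ be the closure, for locally uniform convergence on $\Sk$, of the set of positive multiples of the functions $\hat f$. These play the role of linear functions. A compact set $K\subset\Sk$ is \emph{convex} if it is an intersection of sets $\{\hat f\leq s\}$, or a Hausdorff limit of such intersections. It is \emph{$A$-balanced} if $0\in K$ and
\[
-\min_Kg\leq A\max_Kg\qquad\text{for all } g\in\cP .
\]

\begin{definition}\label{maindef}
A flat is a convex set $K\neq\{0\}$ which is $A$-balanced for some $A$ and on which a non-zero element of $\cP$ vanishes. The vanishing complex $\cV$ is the simplicial complex whose simplices are the finite sets of regular functions $\{f_0,\ldots,f_p\}$ such that $\hat f_0,\ldots,\hat f_p$ are all negative at some point of $\Sk$.
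\end{definition}

As a set of valuations, $\Sk$ does not depend on $X$, and so neither do these definitions. We regard the empty complex as not contractible. The main result of the paper is the following.

\begin{theorem}\label{theorem}
Let $(M,\mu)$ be log Calabi-Yau. Suppose that $\Sk$ has no flats and that $\cV$ is not contractible. Then equation \eqref{CY} has a complete solution $\omega=\dd u$ with cone angle $2\pi\beta_j$ along $E_j$. It satisfies
\[
C^{-1}t^{1+k/n}\leq u\leq Ct^{1+k/n},\qquad |\partial u|^2_\omega\leq Cu,
\]
and the volume of a ball of large radius $R$ about a fixed point is comparable to $R^{2nk/(n+k)}$.
\end{theorem}

Having cone singularities means here that $\omega$ is smooth off $E$ and locally quasi-isometric to the standard flat model along $E$.

Tian and Yau \cite{TY} constructed complete Calabi-Yau metrics on the complement of a smooth anticanonical divisor in a Fano manifold. The Tian-Yau problem asks when they exist if the divisor has simple normal crossings. Collins and Li \cite{CL} solved it for two proportional ample components and $n\geq3$. The real Monge-Amp\`ere equation which models the case of more components is studied in \cite{CTY,CT,CFT}, and the recent preprint \cite{Ample} treats ample components that need not be proportional. On surfaces and on character varieties there are also the hyperk\"ahler metrics of Hein \cite{Hein} and Biquard-Boalch \cite{BB}. For cone singularities, de Borbon and Spotti \cite{dBS} proved ALE and asymptotically conical existence theorems when $E$ is compact. They raised the case of non-compact $E$, and predicted a metric of Tian-Yau type on $\C^2$ with angle $2\pi(d-2)/d$ along a curve of degree $d$.

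Theorem \ref{theorem} allows an arbitrary dual complex. In particular it reaches the case $k=n$ of maximal boundary, which is the one that occurs in mirror symmetry. For instance, it solves the Tian-Yau problem for a general hypersurface of degree $(1,\ldots,1)$ in $(\PP^1)^{n+1}$ with its $n+1$ divisors at infinity, none of which is big (Corollary \ref{cor1}). To our knowledge these are the first solutions with maximal boundary in every dimension on manifolds that are not built as products. The theorem also confirms the prediction of \cite{dBS}. It is a sufficient condition only, and it does not contain the result of \cite{CL}, where the skeleton has a flat.

The proof uses no ansatz at infinity. We solve a family of Monge-Amp\`ere equations on $X$, parametrized by the cone over a subcomplex of $\cV$, and follow the sublevel sets of the potentials from a very large scale down to scale one. A Jensen type inequality, together with a Brunn-Minkowski inequality on $\Sk$, shows that these sets stay round unless the minimum of the potential lies far out. In that case some regular function is very small near the minimum. If this happened for every parameter, the subcomplex would be contractible in $\cV$. The use of balanced and round sublevel sets is modelled on \cite{Caf,CT}. Tian-Yau metrics appear as limits of negatively curved K\"ahler-Einstein metrics in \cite{LLV}. A non-contractible complex was used to produce Einstein metrics, in the homogeneous setting, by B\"ohm \cite{Bohm}.

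The plan of the paper is the following. Section \ref{prelimsect} relates plurisubharmonic functions on $M$ to functions on $\Sigma$ and proves the Brunn-Minkowski inequality. Section \ref{proofsect} contains the proof of Theorem \ref{theorem}. In Section \ref{examplessect} we check its hypotheses for three families. Section \ref{gensect} gives a version with a finite group of symmetries, and Section \ref{lastsect} says what remains open.

\section{Analytic preliminaries}\label{prelimsect}

We write $M_R=\{t\leq R\}$ and $\alpha=1+k/n$, so that $n(\alpha-1)=k$. We use freely the comparison principle, the Chern-Levine-Nirenberg inequality and Skoda's uniform integrability theorem, see \cite{GZ}. We also use Ko\l odziej's theorems \cite{Kol,GZ}. If a measure $\nu$ on $X$ has density in $L^p$ with $p>1$, then $(\omega_X+\dd\rho)^n=e^\rho\nu$ has a unique continuous solution, which depends continuously in $C^0$ on the density. If $\nu$ has the right mass, then $(\omega_X+\dd\rho)^n=\nu$ has a continuous solution whose oscillation is bounded in terms of the $L^p$-norm.

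\subsection{Local model at infinity}
Cover $X$ by finitely many unit polydiscs, with coordinates defined up to radius $4$, in which $B=\{z_1\cdots z_m=0\}$. For a point $q\in M$ in one of them we define a \emph{box} and a torus inside it:
\begin{align*}
\mathbb{B}(q)&=\{1/2<|z_i/z_i(q)|<2\text{ for }i\leq m,\ \ |z_i|<2\text{ for }i>m\},\\
\mathbb{T}(q)&=\{|z_i|=|z_i(q)|\text{ for }i\leq m,\ \ |z_i|=1\text{ for }i>m\}.
\end{align*}
After rescaling the coordinates, every box is one of finitely many fixed domains. On it, $\mu$ is $e^{-\sum a_ix_i(q)}$ times a density which is bounded below and bounded in $L^{p_0}$, for some $p_0>1$.

The map $(x_i):M\to\R^I$ has bounded oscillation on boxes and its image is at bounded Hausdorff distance from $\Sigma$. We change it by a bounded amount to get a Borel map $x:M\to\Sigma$. Integration in polar coordinates (compare \cite{BJ}) shows that $r^{-k}(x/r)_*\mu$ converges, as $r\to\infty$, to a measure on $\Sk$ which is a positive multiple of Lebesgue measure on each $k$-dimensional orthant. We denote it by $|\cdot|$. In the same way
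\begin{equation}\label{offskeleton}
\mu\big(M_R\cap\{\mathrm{dist}(x,\Sk)\geq s\}\big)\leq CR^ke^{-cs}.
\end{equation}

\begin{lemma}\label{functionlem}
For each regular function $f\neq0$ there are $C,c>0$ such that $\log|f|^2\leq\hat f(x)+C$ on $M$ and
\[
\mu\big(M_R\cap\{\log|f|^2\leq\hat f(x)-s\}\big)\leq CR^ke^{-cs}.
\]
\end{lemma}

\begin{proof}
In a chart, $f$ is a finite sum of monomials from its expansion multiplied by holomorphic functions. This gives the upper bound. Cauchy's inequality for the same finitely many monomials gives $\max_{\mathbb{T}(q)}\log|f|^2\geq\hat f(x(q))-C$. So the functions $\log|f|^2-\hat f(x(q))$ on the boxes form a relatively compact family of plurisubharmonic (psh) functions. Apply Skoda's theorem and H\"older's inequality, and sum over boxes.
\end{proof}

\subsection{Tropical limits}
The next statement is in the spirit of the hybrid limits of \cite{Favre,Li}. Its proof uses Demailly's approximation \cite{Dem}.

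\begin{proposition}\label{tropprop}
Let $r_j\to\infty$. Let $u_j\geq0$ be psh functions on $M$ such that $r_j^{-\alpha}\sup_{M_{Nr_j}}u_j$ is bounded for each $N$. After passing to a subsequence, there is $w:\Sigma\to\R$ with the following properties.
\begin{enumerate}
\item If $x(q_j)/r_j\to v$, then on the boxes $\mathbb{B}(q_j)$ the functions $r_j^{-\alpha}u_j$ are at most $w(v)+o(1)$ and converge to $w(v)$ in $L^1_{loc}$.
\item The function $w$ is continuous, and convex on each orthant. If $K\subset\Sigma$ is compact and $\hat f(v)\leq\max_K\hat f$ for all $f$, then $w(v)\leq\max_Kw$.
\end{enumerate}
\end{proposition}

We call $w$ the \emph{tropical limit} of $u_j$ at scale $r_j$.

\begin{proof}
Consider first a sequence $f_j\neq0$ in a finite dimensional subspace of $\cO(M)$, with norms at most $e^{Cr_j}$. Along a subsequence we can write $f_j=\sum_b\lambda_{b,j}e_b$, with fixed functions $e_b$ and $\lambda_{b+1,j}/\lambda_{b,j}\to0$. Indeed, take for $e_1$ a limit of $f_j/\|f_j\|$, project to a complement of $e_1$, and repeat. We may assume that $-r_j^{-1}\log|\lambda_{b,j}|^2\to c_b\in\R\cup\{+\infty\}$. The $c_b$ are non-decreasing in $b$.

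We claim that, if $x(q_j)/r_j\to v$, the suprema of $r_j^{-1}\log|f_j|^2$ over $\mathbb{B}(q_j)$ and over $\mathbb{T}(q_j)$ both tend to
\begin{equation}\label{maxform}
\max_b\,(\hat e_b(v)-c_b).
\end{equation}
The upper bound follows from Lemma \ref{functionlem}. For the lower bound we may suppose that \eqref{maxform} is finite and that the $q_j$ lie in one chart. Let $b$ be the first index attaining the maximum, and let $z^\gamma$ be a monomial of $e_b$ which computes $\hat e_b(v)$. This monomial does not occur in any earlier $e_{b'}$, because then $b'$ would attain the maximum too. Its coefficient in $f_j$ is therefore comparable to $\lambda_{b,j}$, and Cauchy's inequality proves the claim.

Now fix $N$. For a large integer $N'$ let $\phi_j=\max\{r_j^{1-\alpha}u_j,\,N'(t-Nr_j)\}$ on $M_{2Nr_j}$, and extend it to $M$ by the second entry. This is psh and equals $r_j^{1-\alpha}u_j$ on $M_{Nr_j}$. By the Ohsawa-Takegoshi theorem there are $p_1$ and $C$, depending only on $(X,\omega_X)$, with the following property. For every integer $p\geq1$ and every $q\in M$ there is $f$ with
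\[
\deg f\leq pN'+p_1,\qquad |f(q)|^2=e^{p\phi_j(q)},\qquad \int_M|f|^2e^{-p\phi_j-p_1t}\omega_X^n\leq C .
\]
Let $\phi_{j,p}=p^{-1}\log\sum_l|f_{j,l}|^2$, where the $f_{j,l}$ are an orthonormal basis of the functions of degree at most $pN'+p_1$ for this $L^2$-norm. Then $\phi_j\leq\phi_{j,p}+C/p$. The mean value inequality on a slightly smaller box $\mathbb{B}'(q)$ gives $\max_{\mathbb{T}(q)}\phi_{j,p}\leq\sup_{\mathbb{B}'(q)}\phi_j+Ct(q)/p+C_p$. By the claim and a diagonal argument, there are functions $w_p$ of the form \eqref{maxform} such that
\[
\limsup_j\ r_j^{-1}\sup_{\mathbb{B}(q_j)}\phi_j\leq w_p(v)\leq\liminf_j\ r_j^{-1}\sup_{\mathbb{B}'(q_j)}\phi_j+Ct(v)/p .
\]
Hence $w_p$ converges locally uniformly. The limit satisfies (2) because each $w_p$ does, and it satisfies (1) on $\{t<N\}$ by Hartogs' lemma. Finally let $N\to\infty$ along a diagonal subsequence.
\end{proof}

\subsection{A maximum principle}

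\begin{lemma}\label{loglem}
Let $\nu$ be a measure on $X$ of mass $\int_X\omega_X^n$ whose density has $L^{p_0}$-norm at most $e^R$, with $R\geq1$. Then $\nu(\rho<\sup\rho-s)\leq Ce^{R-cs}$ for every $\omega_X$-psh function $\rho$. If $(\omega_X+\dd\rho)^n=\nu$, then $\mathrm{osc}\,\rho\leq CR$.
\end{lemma}

\begin{proof}
Let $\sup\rho=0$ and $G=\{\rho<-s\}$, and fix $1<p<p_0$. By Skoda and H\"older, the density of $1_G\nu$ has $L^p$-norm at most $Ce^{R-cs}$. This proves the first statement. For the second, take $s=CR$ so that this norm is small. We can then solve $(\omega_X+\dd\rho')^n=2^n1_G\nu+c'\omega_X^n$ with $c'>0$ and $-C\leq\rho'\leq0$. On the open set $\{\rho<\rho'/2-s\}\subset G$, the Monge-Amp\`ere measure of $\rho'/2$ is strictly larger than that of $\rho$. By the comparison principle this set is empty.
\end{proof}

\begin{lemma}\label{maxlem}
Let $u,\psi$ be continuous psh functions on $M$ with $(\dd u)^n\leq A\mu$ and $G=\{u<\psi\}\subset M_R$. If $m\geq\max\{\mu(G),e^{-R}\}$, then $\psi-u\leq CR(Am)^{1/n}$.
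\end{lemma}

\begin{proof}
The density of $1_G\mu/m$ has $L^{p_0}$-norm at most $e^{CR}$. By Lemma \ref{loglem} there is a psh function $\phi=t+\rho$ with $(\dd\phi)^n\geq c\,1_G\mu/m$ and $-CR\leq\phi\leq0$ on $M_R$. The comparison principle on $G$ gives $u\geq\psi+(Am/c)^{1/n}\phi$.
\end{proof}

This lets us pass from inequalities on $\Sk$ to pointwise inequalities on $M$.

\begin{lemma}\label{transferlem}
Let $u_j,\psi_j$ be continuous psh functions with tropical limits $w,w'$ at scale $r_j$. Suppose that $(\dd u_j)^n\leq A\mu$, that $w\geq w'$ on $\Sk$, and that $u_j\geq\psi_j$ outside $M_{Nr_j}$ for a fixed $N$. Then $u_j\geq\psi_j-o(r_j^\alpha)$ uniformly on $M$.
\end{lemma}

\begin{proof}
Let $\eta>0$. By Proposition \ref{tropprop}(1) and \eqref{offskeleton}, the set $\{u_j<\psi_j-\eta r_j^\alpha\}$ has measure $o(r_j^k)$. Apply Lemma \ref{maxlem} and let $\eta\to0$.
\end{proof}

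\subsection{Convex sets in the skeleton}
In general $\Sk$ is not a convex cone in a vector space, but it behaves like one in the following sense.

\begin{proposition}\label{BMprop}
For regular functions $f_1,\ldots,f_N$, the function
\[
V(s_0,\ldots,s_N)=\big|\{t\leq s_0,\ \hat f_1\leq s_1,\ \ldots,\ \hat f_N\leq s_N\}\big|
\]
is log-concave. Consequently, if $K\subset\Sk$ is a compact intersection of sets $\{\hat f\leq s\}$, then
\begin{equation}\label{meanvalue}
\int_K\big(\max_Kg-g\big)\geq2^{-k-1}|K|\,\big(\max_Kg-\min_Kg\big)\qquad\text{for all } g=\hat f .
\end{equation}
\end{proposition}

\begin{proof}
Fix $m>0$. For $s\in\C^{N+1}$ let
\[
\phi_s=m\max\big\{0,\ t/r-\mathrm{Re}\,s_0,\ r^{-1}\log|f_1|^2-\mathrm{Re}\,s_1,\ \ldots,\ r^{-1}\log|f_N|^2-\mathrm{Re}\,s_N\big\}.
\]
The weight $\phi_s+\sum(1-\beta_j)\log|F_j|^2$ is psh in all variables and has logarithmic growth. It therefore defines a semipositive singular metric on a multiple of $L$ over $X\times\C^{N+1}$. The theorem of Berndtsson-P\u aun \cite[Theorem 0.1]{BP} states that the logarithm of the fibrewise Bergman kernel of the adjoint bundle is then psh.

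The square integrable sections are the forms $f\Omega$ with $\int|f|^2e^{-\phi_s}\mu<\infty$. A non-constant $f$ has a pole, so $\deg f\geq c>0$. By \eqref{filling} we have $\hat f\geq c't$ on an open subcone of $\Sk$, with $c'>0$ independent of $f$. Since $\phi_s\leq Ct/r+O(1)$, Lemma \ref{functionlem} shows that the integral diverges once $r$ is large. So the only sections are the constants, and $\int e^{-\phi_s}\mu$ is log-concave in $s\in\R^{N+1}$. By Lemma \ref{functionlem} again, $r^{-k}\int e^{-\phi_s}\mu$ tends to $V(s)$ as $r\to\infty$ and then $m\to\infty$.

Since $V$ is also homogeneous of degree $k$, the function $V^{1/k}$ is concave where it is positive. Write $K$ as a decreasing intersection of compact neighbourhoods $K'$, each defined by finitely many inequalities. The measure $|K'\cap\{g\leq s\}|$ is positive for $s>\min_Kg$, because $\Sk$ has pure dimension, and it is at least $|K|$ for $s=\max_Kg$. Use concavity and let $K'$ decrease to $K$. We find that $g\leq(\min_Kg+\max_Kg)/2$ on a subset of $K$ of measure at least $2^{-k}|K|$, which gives \eqref{meanvalue}.
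\end{proof}

The absence of flats enters only through the next lemma.

\begin{lemma}\label{roundlem}
Suppose that $\Sk$ has no flats. For each $A$ there is $c>0$ such that every convex $A$-balanced set $K$ satisfies $\max_K\hat f\geq c\,\deg f\,\max_Kt$ for all $f$.
\end{lemma}

\begin{proof}
The functions $\hat f/\deg f$ are uniformly Lipschitz. This is the main theorem of \cite{BFJ}, applied at the vertex of the affine cone over $(X,L)$. If the lemma fails, there are convex $A$-balanced sets $K_j$ with $\max_{K_j}t=1$, and functions $g_j=\hat f_j/\deg f_j$ with $\max_{K_j}g_j\to0$. Pass to limits $K$ and $g\in\cP$. The set $K\neq\{0\}$ is convex and $A$-balanced, and $g\neq0$ by \eqref{filling}. Since $\max_Kg=0$, the function $g$ vanishes on $K$. So $K$ is a flat.
\end{proof}

\section{Proof of Theorem \ref{theorem}}\label{proofsect}

\subsection{Approximate solutions}
By Whitehead's theorem there is a finite subcomplex $\cL\subset\cV$, with vertices $f_1,\ldots,f_N$, whose inclusion does not extend to the cone
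\[
\Xi=\Big\{\xi\in\R^N_{\geq0}:\ \sum\xi_i\leq1,\ \text{and } \{f_i:\xi_i>0\}\text{ is empty or a simplex of }\cL\Big\}.
\]
If $\cV$ is empty then so is $\cL$, and $\Xi$ is a point. After blowing up centres in $B$ we may assume that the $f_i$ and the $F_j$ extend to morphisms $X\to\PP^1$. Fix $\delta>0$ such that for each simplex of $\cL$ there is $v\in\Sk$ with $t(v)<1$ and $\hat f_i(v)<-2\delta$ for all its vertices.

Fix $m_0$ so large that the density of $e^{(1-m_0)t}\mu$ vanishes along $B$ and lies in $L^{p_0}$. Let $\lambda>1$ and $\lambda'=2+\lambda\sum\deg f_i$. For $T\geq\lambda'$ and $\xi\in\Xi$ set
\[
\chi=m_0\log(1+e^{t-T}),\qquad\mu_T=T^{-k}e^{-\chi}\mu,\qquad\Psi=\frac{\lambda}{T}\sum_i\xi_i\log\big(1+e^{2\delta T}|f_i|^2\big).
\]
The functions $\chi$ and $\Psi$ are psh. By Ko\l odziej's theorem there is a unique psh function $U$ such that
\begin{equation}\label{approx}
(\dd U)^n=T^{-n}e^{U-\Psi}\mu_T,\qquad U-\lambda't/T\in C^0(X),
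\end{equation}
and $U$ depends continuously on $\xi$ in the uniform norm. Define $u=u_{\xi,T}=T^\alpha(U-\min U)$. Then
\begin{equation}\label{density}
(\dd u)^n=e^{U-\Psi-\chi}\mu .
\end{equation}

\begin{lemma}\label{initiallem}
There are $\lambda$ and $C_1\geq1$ such that, for all large $T$ and all $\xi\in\Xi$:
\begin{enumerate}
\item $(\dd u)^n\leq C_1\mu$ on $M$ and $(\dd u)^n\geq C_1^{-1}\mu$ on $M_T$;
\item $T^{\alpha-1}(t-C_1T)\leq u\leq C_1T^{\alpha-1}(t+T)$;
\item if $\xi_i\geq1/N$, then $\log|f_i|^2<-\delta T$ on $\{u\leq1\}$.
\end{enumerate}
\end{lemma}

\begin{proof}
In this proof $C$ and $c$ do not depend on $\lambda$. The mass of $e^{t/T}\mu_T$ lies between $c$ and $C$, and its density has $L^{p_0}$-norm at most $e^{CT}$. Lemma \ref{loglem} gives a psh function $\phi$ with $|\phi-t/T|\leq C$ and $(\dd\phi)^n\geq cT^{-n}e^{t/T}\mu_T$. Then $\Psi+\phi-C$ is a subsolution of \eqref{approx} which grows more slowly than $U$. By comparison,
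\begin{equation}\label{lower}
U\geq\Psi+t/T-C .
\end{equation}

By the choice of $\delta$ and Lemma \ref{functionlem}, we have $\Psi\leq1$ on a subset of $M_T$ of $\mu_T$-measure at least $c$. Integrating \eqref{approx} gives $\int e^{U-\Psi}\mu_T=\lambda'^n\int\omega_X^n$. Hence $U\leq C+n\log\lambda'$ on a subset of $M_T$ of $\mu_T$-measure at least $c/2$. The first statement of Lemma \ref{loglem}, applied to $TU/\lambda'-t$, now gives $U\leq\lambda'(t/T+C)$.

On $\{u\leq1\}$, inequality \eqref{lower} gives $\Psi\leq C+n\log\lambda'$. We fix $\lambda$ so large that this is less than $\lambda\delta/N$, which proves (3). Items (1) and (2) follow from \eqref{density} and the two bounds on $U$.
\end{proof}

\subsection{Growth estimate}
Let $\theta_T(t)=t\min\{t,T\}^{\alpha-1}$. We say that $u_{\xi,T}$ is \emph{$\Lambda$-round above $r$} if
\begin{equation}\label{round}
\Lambda^{-1}\theta_T(t)\leq u_{\xi,T}\leq\Lambda\,\theta_T(t)
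\end{equation}
on $\{t>r\}$. By Lemma \ref{initiallem} this holds with $\Lambda=2C_1$ and $r=2C_1T$.

\begin{proposition}\label{keyprop}
There is $\Lambda_0$ with the following property. Let $\Lambda$ be arbitrary. Suppose that $u_j=u_{\xi_j,T_j}$ is $\Lambda$-round above $r_j$, where $r_j\to\infty$ and $r_j\leq2C_1T_j$. Pass to a subsequence along which $u_j$ has a tropical limit $w$ at scale $r_j$, and $T_j/r_j\to\ell\in[1/(2C_1),\infty]$.
\begin{enumerate}
\item If $w(0)=0$, then for large $j$ the bounds \eqref{round} hold with constant $\Lambda_0$ on $\{r_j/2\leq t\leq r_j\}$.
\item If $w(0)>0$, there is $g=\hat f$ such that, for any $f$ with this tropicalization and all large $j$,
\[
\{u_j\leq1\}\subset\{t\leq r_j,\ \log|f|^2<-r_j/2\}.
\]
\end{enumerate}
\end{proposition}

\begin{proof}
We omit the index $j$. Note that $u\geq c_\Lambda r^{\alpha-1}t$ on $\{t>r\}$, so $w\geq c_\Lambda t$ on $\{t\geq1\}$.

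We begin with (2). Let $K=\Sk\cap\{w\leq w(0)/2\}$. It is not empty, by Lemma \ref{transferlem} with $\psi$ constant and the fact that $\min u=0$. By Proposition \ref{tropprop}(2) there is $g=\hat f$ with $\max_Kg<g(0)=0$. After raising $f$ to a power we have $g\leq-1$ on $K$. For small $\vartheta>0$ it follows that $w\geq\vartheta\max\{g+1,0\}$ on $\Sk$, and Lemma \ref{transferlem} applies to $\psi=\vartheta r^{\alpha-1}\max\{\log|f|^2+r,0\}$. This proves (2).

Suppose now that $w(0)=0$. Fix $0<h<\infty$ with $h\leq\ell^\alpha$, and set
\[
K=\Sk\cap\{w\leq h\},\qquad R=\max_Kt,\qquad H=hr^\alpha,\qquad S=\{u<H\}.
\]
The set $K$ is a compact neighbourhood of $0$ in $\Sk$. By Proposition \ref{tropprop} it is an intersection of sets $\{\hat f\leq s\}$, and $\limsup r^{-k}\mu(S)\leq|K|$. Lemma \ref{initiallem} gives $R\leq(C_1+1)\ell$. From now on the constants $C$, $c$, $C_2$ and $A$ are independent of $\Lambda$, $h$, $f$ and the sequence. The terms $O(\cdot)$ and $o(\cdot)$ may depend on all of these. There are four steps.

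\begin{itemize}
\item \emph{Regular functions on $S$.} Let $f$ be non-constant, $g=\hat f$ and $G=\max_Kg$. Then $G>0$ by \eqref{filling}. We claim that for large $j$
\begin{equation}\label{onS}
\log|f|^2\leq C_2Gr\quad\text{and}\quad t\leq C_2Rr\qquad\text{on }S .
\end{equation}
Since $w$ is convex along rays and $w(0)=0$, we have $hg/G\leq\max\{w,h\}$ on $\Sk$. So for $\vartheta\leq1$ the tropical limit of
\[
\psi=\vartheta H\Big(\frac{\log(1+|f|^2)}{Gr}-1\Big)
\]
is at most $w$ on $\Sk$. We check that $u\geq\psi$ outside some $M_{N'r}$. If $\ell=\infty$ this follows from \eqref{round}, because $\alpha>1$. If $\ell<\infty$, Lemma \ref{initiallem} gives $w\leq C_1\ell^{\alpha-1}(t+\ell)$. By homogeneity $hg/G\leq C_1\ell^{\alpha-1}t$ on $\Sk$, and then $h\deg f/G\leq C\ell^{\alpha-1}$ by \eqref{filling}. With $\vartheta=1/(2C)$, the lower bound in Lemma \ref{initiallem}(2) gives what we need.

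Lemma \ref{transferlem} now yields the first inequality in \eqref{onS}. The second follows by applying the first to a basis of sections of a very ample multiple of $L$.

\item \emph{$K$ is balanced.} Fix a closed coordinate ball $Q\subset M$. Since $w(0)=0$, there is $\epsilon>0$ such that $u\leq H/2$ on $M_{\epsilon r}\supset Q$ for large $j$. Let $\phi$ be the largest psh function on $S$ with $\phi\leq H$ on $S$ and $\phi\leq0$ on $Q$. Then
\[
\max\{0,2u-H\}\leq\phi\leq H .
\]
The measure $(\dd\phi)^n$ is supported on $Q$. By comparison with $2u-H$, its mass is at most $2^nC_1\mu(S)$.

The function $\phi'=\max\{3\phi,u+H\}$ equals $3\phi$ on $\{u\geq4H/5\}$. Let $\psi=\log|f|^2-C_2Gr$, which is non-positive on $S$. Integration by parts gives
\[
\int_S\psi\big((\dd\phi')^n-(3\,\dd\phi)^n\big)=\int_S(\phi'-3\phi)\,\dd\psi\wedge\Theta\geq0,
\]
where $\Theta$ is a closed positive current; to justify this, first truncate $\psi$ from below. Therefore
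\begin{equation}\label{jensen}
\int_{\{\phi<H/3\}}(-\psi)(\dd u)^n\leq3^n\int_Q(-\psi)(\dd\phi)^n .
\end{equation}

Consider the right hand side. The function $\max\{\phi,\,4H(\epsilon r)^{-1}(t-\epsilon r/2)\}$ on $M_{\epsilon r}$ extends by its second entry to a psh function on $M$ which vanishes on $Q$. By compactness of normalized $\omega_X$-psh functions, $\phi=O(r^{\alpha-1})$ on a fixed neighbourhood of $Q$. The Chern-Levine-Nirenberg inequality gives $\int_Q|\log|f|^2|(\dd\phi)^n=O(r^k)$. So the right hand side of \eqref{jensen} is at most $(CG|K|+o(1))r^{k+1}$.

For the left hand side, extend $\max\{\phi,4u-2H\}$ to $M$ by its second entry. Let $w'$ be a tropical limit of this psh function. It vanishes on $Q$, so $w'(0)=0$. On $K/3$ we have $w\leq h/3$, hence $w'\leq h$. By convexity $w'\leq h/4$ on $K/12$. Put $\kappa=1/(12+2C_1)$. For large $j$, the points with $x/r$ in a small neighbourhood of $\kappa K$ lie in $\{\phi<H/3\}\cap M_T$. Divide \eqref{jensen} by $r^{k+1}$ and use Lemmas \ref{functionlem} and \ref{initiallem}(1) to obtain
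\[
\int_{\kappa K}(C_2G-g)\leq CG|K|,\qquad\text{and so}\qquad\int_K(G-g)\leq CG|K| .
\]
By \eqref{meanvalue} we get $-\min_Kg\leq AG$. Thus $K$ is $A$-balanced.

\item \emph{The size of $K$.} By Lemma \ref{roundlem}, every $v\in\Sigma$ with $t(v)\leq cR$ satisfies $\hat f(v)\leq\max_K\hat f$ for all $f$. Hence
\begin{equation}\label{inradius}
w\leq h\qquad\text{on }\Sigma\cap\{t\leq cR\}.
\end{equation}
Let $\rho=cRr$, with $c$ so small that $\rho\leq T$. Then $u\leq2H$ on $M_\rho$ for large $j$. The function $\max\{u,\,8H\rho^{-1}(t-\rho/2)\}$ extends from $M_\rho$ to a psh function on $M$ of total Monge-Amp\`ere mass $C(H/\rho)^n$. It equals $u$ on $M_{\rho/2}$, so $\rho^k\leq C(H/\rho)^n$. In the other direction, Lemma \ref{maxlem} with $\psi=H$, together with \eqref{onS}, gives $H\leq C(Rr)^{\alpha}$. Altogether
\begin{equation}\label{size}
ch^{1/\alpha}\leq R\leq Ch^{1/\alpha}.
\end{equation}

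\item \emph{Pointwise bounds.} It is enough to consider points $q_j$ with $t(q_j)/r_j\to\sigma\in[1/2,1]$. Take $h=(c\sigma)^\alpha$ with $c$ small. By \eqref{onS} and \eqref{size} the point $q_j$ is not in $S$, which is the lower bound. If $\sigma\leq c\ell$, the upper bound follows from \eqref{inradius} and \eqref{size} with $h=(C\sigma)^\alpha$. If $\sigma>c\ell$, it follows from Lemma \ref{initiallem}(2).\qedhere
\end{itemize}
\end{proof}

\subsection{Choice of the parameter}
Fix $\Lambda=\max\{\Lambda_0,2C_1\}$. Let $r(\xi,T)\leq2C_1T$ be the least $r\geq1$ such that $u_{\xi,T}$ is $\Lambda$-round above $r$.

\begin{proposition}\label{shootprop}
There are $T_j\to\infty$ and $\xi_j\in\Xi$ such that $r(\xi_j,T_j)$ is bounded.
\end{proposition}

\begin{proof}
Suppose instead that $\inf_\xi r(\xi,T)\to\infty$ as $T\to\infty$. The functions $\hat f$ are piecewise linear with integer slopes, so there are only countably many of them. Extend $f_1,\ldots,f_N$ to a sequence $f_1,f_2,\ldots$ in which each of them occurs. Put $\delta'=\min\{1/4,\delta/(2C_1)\}$ and consider the condition
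\begin{equation}\label{Wi}
\{u_{\xi,T}\leq1\}\subset\{t<R,\ \log|f_i|^2<-\delta'R\}.
\end{equation}

We claim that there is $N'\geq N$ such that, for all large $T$ and all $\xi$, condition \eqref{Wi} holds with $R=2r(\xi,T)$ for some $i\leq N'$. If not, there are $(\xi_j,T_j)$ with $T_j\to\infty$ for which it fails for all $i\leq j$. Apply Proposition \ref{keyprop} with $r_j=r(\xi_j,T_j)$. Its first alternative contradicts the minimality of $r_j$, and its second contradicts the choice of $(\xi_j,T_j)$.

Next, let $J\subset\{1,\ldots,N'\}$ be a non-empty set which does not span a simplex of $\cV$. Then $\max_{i\in J}\hat f_i\geq-C\,\mathrm{dist}(\cdot,\Sk)$ on $\Sigma$. By \eqref{offskeleton} and Lemma \ref{functionlem},
\[
\mu\big(\{t<R,\ \log|f_i|^2<-\delta'R\text{ for all }i\in J\}\big)\leq Ce^{-cR}.
\]
If this set contains $\{u\leq1\}$, then Lemma \ref{maxlem} with $\psi=1$ gives $1\leq CRe^{-c'R}$. So $R\leq R_0$, for some $R_0$ independent of $T$, $\xi$ and $J$.

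Fix a large $T$. Let $W_i\subset\Xi$ be the set of $\xi$ for which \eqref{Wi} holds with some $R>R_0$. These sets are open, and $W_1,\ldots,W_{N'}$ cover $\Xi$ by the claim. If $\cap_{i\in J}W_i\neq\emptyset$, then $J$ spans a simplex of $\cV$: apply the previous paragraph with the smallest of the values of $R$ involved. A partition of unity subordinate to the cover therefore defines a continuous map $\Xi\to\cV$.

By Lemma \ref{initiallem}, with $R=2C_1T$, the base $\cL=\{\sum\xi_i=1\}$ is covered by the sets $W_i\cap\{\xi_i>0\}$ with $i\leq N$. A partition of unity subordinate to this second cover defines a map $\cL\to\cV$. It is linearly homotopic both to the inclusion and to the restriction of the first map. So the inclusion of $\cL$ extends to $\Xi$, contrary to our choice.
\end{proof}

\subsection{Passing to the limit}
Take $(\xi,T)$ from the sequence of Proposition \ref{shootprop}. Then \eqref{round} holds on all of $M$ up to a uniform additive constant. In \eqref{approx} replace each $|F_j|^2$ by $|F_j|^2+\tau$. For $\tau=\tau(T)\to0$ small enough this changes $u$ by at most $1$, and we keep the notation $u\geq0$ and $\omega=\dd u$.

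The right hand side of \eqref{approx} is now $e^{\varphi}\prod|s_i|^{2\gamma_i}$ times a smooth volume form, where $\varphi=U-\lambda't/T$ and the $\gamma_i\geq0$ are bounded independently of $T$. For such equations $\varphi$ is smooth on $M$ and has bounded Laplacian on $X$, see \cite{Yau,Paun}. Hence $\omega\geq c_Te^{-Ct}\omega_X$ and $|\partial u|^2_\omega\leq C_Te^{Ct}$, with $C$ independent of $T$. With $\epsilon=T^{-\alpha}$, equation \eqref{density} gives
\begin{equation}\label{ricci}
\mathrm{Ric}(\omega)\geq-\epsilon\omega+\sum_j(1-\beta_j)\,\dd\log(|F_j|^2+\tau).
\end{equation}
We write $\Delta=\mathrm{tr}_\omega\dd$, so that $\Delta u=n$.

\emph{Gradient estimate.} Let $Y=|\partial u|^2_\omega$. We have $\Delta Y\geq|\nabla^{2,0}u|^2+n-\epsilon Y$ and $|\partial Y-\partial u|^2\leq Y|\nabla^{2,0}u|^2$. Therefore
\[
\Delta\log Y\geq-\epsilon-2Y^{-1}\mathrm{Re}\langle\partial\log Y,\partial u\rangle .
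\]
Let $\eta=C'T^{1-\alpha}\geq\epsilon$ with $C'$ large. By Lemma \ref{initiallem}(2), the function $\log Y-\log(1+u)-\eta(1+u)$ attains a maximum. At that point
\[
\frac{Y}{(1+u)^2}\leq\epsilon+(n+2)\Big(\frac1{1+u}+\eta\Big).
\]
It follows that $Y\leq(n+3)(1+u)e^{\eta(1+u)}$ there, and hence everywhere.

\emph{$C^2$-estimate.} Embed $M$ in an affine space with coordinates $z$, and set
\[
\omega_\tau=\dd|z|^2+\sum_j(|F_j|^2+\tau)^{\beta_j-1}\,i\,dF_j\wedge d\overline{F}_j,\qquad P=1+|z|^2+\sum_j(|F_j|^2+\tau)^{\beta_j}.
\]
For a holomorphic $1$-form $\sigma$, Bochner's formula bounds $\Delta\log|\sigma|^2$ below by the Ricci curvature in the direction dual to $\sigma$. The form $\dd\log(|F_j|^2+\tau)$ is a multiple of $i\,dF_j\wedge d\overline{F}_j$, so its value in the direction dual to $dF_j$ is its trace. By \eqref{ricci}, each summand of $\mathrm{tr}_\omega\omega_\tau$ satisfies $\Delta\log(\cdot)\geq-\epsilon$, and then so does the sum.

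Since $\log(P-1)$ is psh, we have $\dd\log P\geq P^{-2}\dd P\geq cP^{-2}\omega_\tau$. The function $\log\mathrm{tr}_\omega\omega_\tau+\log P-u$ attains a maximum, and there $\mathrm{tr}_\omega\omega_\tau\leq CP^2$. By \eqref{round} the function $3\log P-u$ is uniformly bounded above. We conclude that $\omega\geq ce^{-u}\omega_\tau$. The volume forms of $\omega$ and $\omega_\tau$ are uniformly comparable on compact sets, so the two metrics are uniformly equivalent there.

\emph{The limit.} Along a subsequence, $u$ converges in $C^1_{loc}(M\setminus E)$ to a locally bounded psh function on $M$. The exponent $U-\Psi-\chi$ in \eqref{density} is locally uniformly bounded. Off the zeros of the $f_i$ it equals $\min U-2\lambda\delta\sum\xi_i+o(1)$, so we may assume that it tends to a constant almost everywhere. After multiplication by a constant, the limit solves \eqref{CY}. It has locally bounded Laplacian off $E$, so it is smooth there by \cite{Wang} and Schauder theory. The $C^2$-estimate gives the cone singularities. After adding a constant, \eqref{round} and the gradient estimate give the inequalities in Theorem \ref{theorem}. In particular $\sqrt u$ is proper and Lipschitz, so $\omega$ is complete.

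\emph{Volume growth.} The ball of radius $R$ lies in $\{u\leq CR^2\}$, so its volume is at most $CR^{2k/\alpha}$. For the lower bound, work in a chart at a general point of the stratum of a $k$-dimensional orthant of $\Sk$. Integrate by parts twice against a cut-off function of the variables $\log|z_i|$, $i\leq k$. This shows that the mean of $|z_i\partial_{z_i}|^2_\omega$ over the region $\{\rho/2\leq-\log|z_i|\leq2\rho,\ i\leq k\}$ is $O(\rho^{\alpha-2})$. Consider the paths
\[
s\mapsto(e^{-sv_1+i\theta_1},\ldots,e^{-sv_k+i\theta_k},z_{k+1},\ldots,z_n),\qquad1\leq s\leq\rho,\quad v\in[1,2]^k .
\]
Summing over dyadic intervals of $s$, their mean length is $O(\rho^{\alpha/2})$. So a set of end points of volume $c\rho^k$ lies within distance $C\rho^{\alpha/2}$ of a fixed point. Since $2k/\alpha=2nk/(n+k)$, this completes the proof of Theorem \ref{theorem}.

\section{Examples}\label{examplessect}

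Let $\cE\subset\Sk$ be the set where some $\hat f$ is negative. In each example below, $\Sk$ is identified with a convex cone on which all the $\hat f$ are convex. Convex sets are then convex in the usual sense, and $\cV$ is homotopy equivalent to $\cE$ by the nerve theorem.

If $B$ is irreducible, then $\hat f=(\deg f)\,t$. So there are no flats and $\cV$ is empty. For $E=\emptyset$ we recover the existence of an exact Tian-Yau metric. Now let $E\subset\C^2$ be a smooth curve of degree $d\geq3$, transverse to the line at infinity, and let $\beta=(d-2)/d$. That line has $a=0$, and we obtain the metric predicted in \cite[Section 5]{dBS}. Its volume growth is $R^{4/3}$.

\subsection{Maximal boundary}
Let $n\geq2$ and let $P(z_0,\ldots,z_n)$ be a general polynomial of degree one in each variable. It defines a Fano manifold $X\subset(\PP^1)^{n+1}$. The divisors $D_i=X\cap\{z_i=\infty\}$ add up to a simple normal crossing anticanonical divisor $D$, whose dual complex is the sphere $S^{n-1}$.

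\begin{corollary}\label{cor1}
The manifold $X\setminus D=\{P=0\}\subset\C^{n+1}$ has a complete Calabi-Yau metric with volume growth $R^n$.
\end{corollary}

\begin{proof}
We have $\Sk=\{v\in\R^{n+1}:\min v=0\}$. For a non-empty proper subset $J\subset\{0,\ldots,n\}$, let $P_J$ be the derivative of $P$ with respect to all the variables outside $J$. We claim that
\begin{equation}\label{gJ}
\hat P_J(v)=\sum_{j\in J}v_j-\min_{i\notin J}v_i .
\end{equation}
On the facet $v_l=0$ use the coordinates $\zeta_i=1/z_i$, $i\neq l$, at the point $\cap_{i\neq l}D_i$. Let $\tilde P_J=P_J\prod_{j\in J\setminus l}\zeta_j$. If $l\notin J$, this is a unit. If $l\in J$, the equation $P=0$ expresses $\tilde P_J$ as $\sum_{i\notin J}\zeta_ih_i$. Up to sign, $h_i(0)$ is the coefficient of $\prod_{m\neq i,l}z_m$ in $P$, an affine function of $z_l$, evaluated at our point. It is non-zero for general $P$. This proves \eqref{gJ}.

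For $y\in\mathbb{Z}^{n+1}$ with $\min y=0$, let $\Theta_y$ be the product of the functions $P_{\{i:\,y_i\geq p\}}$ over $1\leq p\leq\max y$. These are analogues of the cluster monomials of \cite{LP}. The leading monomial of $\Theta_y$ is $z^y$ and all its other monomials divide $z^y$. So the $\Theta_y$ form a basis of $\cO(M)$. On the chamber $v_1>\ldots>v_n>v_0=0$ we have $\hat\Theta_y=\sum_{l\geq1}\sigma_lv_l$, where
\[
\sigma_l=y_l-\max\{m_{l+1}-y_l,0\},\qquad m_l=\min\{y_0,y_l,\ldots,y_n\},\qquad m_{n+1}=y_0 .
\]
It follows that $m_l=\min\{m_{l+1},(\sigma_l+m_{l+1})/2\}$, which is strictly increasing in $m_{l+1}$. As $m_1=0$, the vector $\sigma$ determines $y_0$, and then all of $y$. So the $\hat\Theta_y$ take distinct values at a general point of each chamber. Consequently $\hat f=\max_{c_y\neq0}\hat\Theta_y$ for $f=\sum c_y\Theta_y$.

Identify $\R^{n+1}/\R(1,\ldots,1)$ with $\Sk$ by subtracting $\min v$ from each coordinate. Formula \eqref{gJ} becomes
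\[
\hat P_J=\sum_{j\in J}v_j-\min_{i\notin J}v_i-(|J|-1)\min v ,
\]
which is convex. Hence all the $\hat f$ are convex. If $0\neq v\in\Sk$ and $J=\{j:v_j=0\}$, then $\hat P_J$ is negative at $v$ and non-positive on the smallest face containing $v$. Thus $\cE=\Sk\setminus0$ is not contractible. It also follows that no flat is contained in a facet: take for $v$ a relative interior point of the flat.

Suppose that $K$ is a flat. Every non-zero element of $\cP$ dominates a non-trivial sum $\sum c_J\hat P_J$ with $c_J>0$, over a chain of subsets $J$. Some such sum is non-positive on $K$, and so vanishes on $K$. If the chain contains a set with $|J|\geq2$, then $\min v$ is affine on $K$, so $K$ lies in a facet. Otherwise the chain is a single set $\{j\}$, and $v_j=\min_{i\neq j}v_i$ on $K$. Again $K$ lies in a facet. So there are no flats, and Theorem \ref{theorem} applies.
\end{proof}

\subsection{Big components}

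\begin{corollary}\label{cor2}
Let $X$ be a Fano manifold and $D=D_1+\ldots+D_k$ a simple normal crossing anticanonical divisor whose dual complex is a simplex. Let $Z=\cap_iD_i$. Suppose that each $D_i$ is big, and that the classes $D_i|_Z$ are pseudoeffective and linearly independent in $N^1(Z)$. Then $X\setminus D$ has a complete Calabi-Yau metric.
\end{corollary}

\begin{proof}
Here $\Sk=\R^k_{\geq0}$. Since $D_i$ is big, there is $f$ with $\hat f\leq Cv_i-\sum_{j\neq i}v_j$. So $\cE$ contains $\partial\Sk\setminus0$, and no flat lies in $\partial\Sk$.

Let $v$ be an interior point with rationally independent coordinates, and let $y$ be the gradient of some $\hat f$ at $v$. The corresponding leading coefficient of $f$ is a non-zero section of $\cO_Z(\sum y_iD_i)$. Hence $y$ lies in the closed convex cone $\Pi=\{y:\sum y_iD_i|_Z\text{ is pseudoeffective}\}$, which contains no line. The vector $\gamma$ with entries $\gamma_i=D_i\cdot L^{n-k-1}\cdot Z>0$ pairs non-negatively with $\Pi$, so $\gamma\notin\cE$. Therefore $\cE$ retracts onto a sphere $S^{k-2}$ and is not contractible.

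Let $K$ be a flat. It meets the interior of $\Sk$. Every $\hat f$ is non-decreasing along the dual cone of $\Pi$, which has non-empty interior. So $K$ contains a ball, which we centre at a point $v$ as above. For every $\epsilon>0$ there is a non-constant $f$, of degree $d$ say, with $\hat f\leq\epsilon d$ on $K$. For large $p$ let
\[
W=\sum_{0\leq m\leq p/d}f^m\cdot H^0(X,\lceil\epsilon p\rceil L)\subset\cO(M).
\]
The closure $Y$ of a general fibre of $f$ has $L^{n-1}\cdot Y\geq cd$. Filtering $W$ by the order of vanishing along $Y$ gives $\dim W\geq c\,\epsilon^{n-1}p^n$. On the other hand, each $0\neq f'\in W$ has $\hat f'\leq C\epsilon p$ on $K$. Since $K$ is balanced, $|\hat f'|\leq C\epsilon p$ on $K$, and the gradient of $\hat f'$ at $v$ has length at most $C\epsilon p$. Filtering by the valuation $v$ gives
\[
\dim W\leq\sum_{|y|\leq C\epsilon p}h^0\Big(Z,\sum y_iD_i\Big)\leq C(\epsilon p)^n .
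\]
This is a contradiction for small $\epsilon$.
\end{proof}

For an example with a non-ample component, blow up a line in $\PP^n$, $n\geq4$. Take $D_1$ to be the pull-back of a general hyperplane and $D_2$ a general member of $|-K_X-D_1|$.

\subsection{Cone singularities on $\C^n$}
Let $F$ be a general polynomial with a given $n$-dimensional Newton polytope $Q\ni0$. Suppose that $(1,\ldots,1)$ lies on the boundary of $(1-\beta)Q$, and let $\mathsf{C}$ be the outer normal cone at that point. Write $\mathsf{O}=\R^n_{\geq0}$. We assume that $\mathsf{C}$ meets the interior of $\mathsf{O}$. We also assume that the two cones are not tangent, in the following sense: if $0\neq y\in\mathsf{O}$ is non-negative on $\mathsf{C}$, then it is positive on $(\mathsf{C}\cap\mathsf{O})\setminus0$.

\begin{corollary}\label{cor3}
If $\mathsf{C}\setminus\mathsf{O}$ is empty or not contractible, then $\C^n$ has a complete Calabi-Yau metric with cone angle $2\pi\beta$ along $\{F=0\}$.
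\end{corollary}

\begin{proof}
Take a smooth toric compactification whose fan refines the normal fan of $Q$. The toric valuation with $\hat z_i=v_i$ has log discrepancy $(1-\beta)\max_Q\langle\cdot,v\rangle-\sum v_i\geq0$. So $\Sk=\mathsf{C}$, and $\hat f$ is the support function of the Newton polytope of $f$. A vector $v^+\in\mathsf{C}$ with positive entries gives \eqref{filling}. Clearly $\cE=\mathsf{C}\setminus\mathsf{O}$.

Let $K$ be a flat. Some $0\neq y\in\mathsf{O}$ is non-positive on $K$, and hence vanishes on $K$. Any point of $K-\mathsf{O}$ in the relative interior of $\mathsf{C}$ belongs to $K$. There is no such point, since moving it along $-v^+$ would make $y$ negative on $K$. So we can separate $K-\mathsf{O}$ from $\mathsf{C}$. This gives $0\neq y'\in\mathsf{O}$ which is non-negative on $\mathsf{C}$ and zero on $K$. By assumption $K\cap\mathsf{O}=\{0\}$. As $\mathsf{C}$ contains no line, the relative interior of $K$ misses $\mathsf{O}$. By \cite[Theorem 20.2]{Rock}, the polyhedral cone $\mathsf{O}$ is then separated from $K$ by a hyperplane which does not contain $K$. So some $y''\in\mathsf{O}$ is non-positive and not identically zero on $K$. Thus $K$ is not balanced, a contradiction.
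\end{proof}

For example, if $F=c_0+\sum c_iz_i+(z_1\cdots z_n)^m$ with $m\geq2$ and $\beta=1-1/m$, then $k=n$ and $\mathsf{C}\setminus\mathsf{O}\simeq S^{n-2}$.

\section{A more general existence theorem}\label{gensect}

Symmetry can rule out flats. Let $\Gamma$ be a finite group of automorphisms of $M$ which preserves $\mu$. Let $\cV^\Gamma\subset\cV$ be the subcomplex spanned by the invariant functions.

\begin{theorem}\label{groupthm}
The conclusion of Theorem \ref{theorem} holds for a log Calabi-Yau pair if no flat is $\Gamma$-invariant and $\cV^\Gamma$ is not contractible.
\end{theorem}

\begin{proof}
Choose $X$ and $t$ equivariantly, and take $\cL\subset\cV^\Gamma$. By uniqueness the solutions of \eqref{approx} are invariant, and so are the sets $K$ in Proposition \ref{keyprop}. Lemma \ref{roundlem} holds for invariant sets with the same proof. In Proposition \ref{keyprop}(2) replace $f$ by the product of its translates. The rest of Section \ref{proofsect} is unchanged.
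\end{proof}

\begin{corollary}
For $n\geq2$ and general $c$, the Markov-Hurwitz hypersurface
\[
M=\{z_0z_1\cdots z_n=z_0^2+\ldots+z_n^2+c\}\subset\C^{n+1}
\]
has a complete Calabi-Yau metric with volume growth $R^n$.
\end{corollary}

\begin{proof}
The proper faces of the Newton polytope are simplices, so the closure of $M$ in a suitable toric variety has normal crossing boundary. For the residue form, the weight $v=(\hat z_i)$ has log discrepancy $\max\{0,2v_0,\ldots,2v_n,\sum v_i\}-\sum v_i\geq0$. Hence $\Sk=\{\sum v_i=2\max v_i\}$.

Let $\Gamma$ be the group of permutations of the coordinates. Then $\cO(M)^\Gamma$ is freely generated by the elementary symmetric functions $e_1,\ldots,e_n$. On the chamber $v_0\geq\ldots\geq v_n$ the functions $\hat e_j=v_0+\ldots+v_{j-1}$ are linearly independent. They are concave in $j$, so $\hat e_j\geq v_0\geq c't$. It follows that $\hat f\geq c''t\deg f$ for invariant $f$, so $\cV^\Gamma$ is empty. For arbitrary $f$, apply this to the coefficients of $\prod_{\gamma\in\Gamma}(s-\gamma^*f)$. We get $\max_\gamma\hat f(\gamma v)\geq c''t(v)\deg f$. This gives \eqref{filling} and excludes invariant flats.
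\end{proof}

\section{Open questions}\label{lastsect}

We have not shown that the condition on $\cV$ is necessary. There is some evidence for it in Corollary \ref{cor3} with $n=k=2$. The excluded case is the one where $\mathsf{C}$ has one edge inside the quadrant and one outside. In that case no positive definite quadratic form has a gradient which maps $\mathsf{C}$ onto the quadrant, so there is no flat model at infinity.

When there are flats, sublevel sets can become thin without their minimum moving. For a product $M_1\times M_2$ the two factors may grow at different rates, and the bounds of Theorem \ref{theorem} then fail for the product metric. In the situation of \cite{CL} the monotonicity formula of \cite{CT} keeps the sublevel sets of the model round. It would be interesting to combine that formula with the argument given here, and to identify the tangent cones at infinity of our metrics.

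\begin{thebibliography}{99}

\bibitem{Ample} \emph{Complete Calabi-Yau metrics on complements of anticanonical divisors with ample components}, arXiv:2612.20812.

\bibitem{BP} B. Berndtsson and M. P\u aun, \emph{Bergman kernels and the pseudoeffectivity of relative canonical bundles}, Duke Math. J. 145 (2008).

\bibitem{BB} O. Biquard and P. Boalch, \emph{Wild non-abelian Hodge theory on curves}, Compos. Math. 140 (2004).

\bibitem{Bohm} C. B\"ohm, \emph{Homogeneous Einstein metrics and simplicial complexes}, J. Differential Geom. 67 (2004).

\bibitem{BFJ} S. Boucksom, C. Favre and M. Jonsson, \emph{A refinement of Izumi's theorem}, in Valuation theory in interaction, Eur. Math. Soc., 2014.

\bibitem{BJ} S. Boucksom and M. Jonsson, \emph{Tropical and non-Archimedean limits of degenerating families of volume forms}, J. \'Ec. polytech. Math. 4 (2017).

\bibitem{Caf} L. Caffarelli, \emph{Boundary regularity of maps with convex potentials}, Comm. Pure Appl. Math. 45 (1992).

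\bibitem{CFT} T. Collins, B. Firester and F. Tong, \emph{Homogeneous optimal transport maps between oblique cones}, arXiv:2511.01692.

\bibitem{CL} T. Collins and Y. Li, \emph{Complete Calabi-Yau metrics in the complement of two divisors}, arXiv:2203.10656.

\bibitem{CT} T. Collins and F. Tong, \emph{Boundary regularity of optimal transport maps on convex domains}, arXiv:2507.05395.

\bibitem{CTY} T. Collins, F. Tong and S.-T. Yau, \emph{A free boundary Monge-Amp\`ere equation and applications to complete Calabi-Yau metrics}, arXiv:2402.10111.

\bibitem{dBS} M. de Borbon and C. Spotti, \emph{ALE Calabi-Yau metrics with conical singularities along a compact divisor}, arXiv:1811.12773.

\bibitem{Dem} J.-P. Demailly, \emph{Regularization of closed positive currents and intersection theory}, J. Algebraic Geom. 1 (1992).

\bibitem{Favre} C. Favre, \emph{Degeneration of endomorphisms of the complex projective space in the hybrid space}, J. Inst. Math. Jussieu 19 (2020).

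\bibitem{GZ} V. Guedj and A. Zeriahi, \emph{Degenerate complex Monge-Amp\`ere equations}, Eur. Math. Soc., 2017.

\bibitem{Hein} H.-J. Hein, \emph{Gravitational instantons from rational elliptic surfaces}, J. Amer. Math. Soc. 25 (2012).

\bibitem{Kol} S. Ko\l odziej, \emph{The Monge-Amp\`ere equation on compact K\"ahler manifolds}, Indiana Univ. Math. J. 52 (2003).

\bibitem{LP} T. Lam and P. Pylyavskyy, \emph{Linear Laurent phenomenon algebras}, Int. Math. Res. Not. (2016).

\bibitem{LLV} M. Li, H. Liu and J. Viaclovsky, \emph{Cusp formation and Tian-Yau bubbles for Cheng-Yau metrics}, arXiv:2612.16761.

\bibitem{Li} Y. Li, \emph{Valuative independence and metric SYZ conjecture}, arXiv:2605.00516.

\bibitem{Paun} M. P\u aun, \emph{Regularity properties of the degenerate Monge-Amp\`ere equations on compact K\"ahler manifolds}, Chin. Ann. Math. Ser. B 29 (2008).

\bibitem{Rock} R. T. Rockafellar, \emph{Convex analysis}, Princeton University Press, 1970.

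\bibitem{TY} G. Tian and S.-T. Yau, \emph{Complete K\"ahler manifolds with zero Ricci curvature. I}, J. Amer. Math. Soc. 3 (1990).

\bibitem{Wang} Y. Wang, \emph{On the $C^{2,\alpha}$ regularity of the complex Monge-Amp\`ere equations}, Math. Res. Lett. 19 (2012).

\bibitem{Yau} S.-T. Yau, \emph{On the Ricci curvature of a compact K\"ahler manifold and the complex Monge-Amp\`ere equation. I}, Comm. Pure Appl. Math. 31 (1978).

\end{thebibliography}

\end{document}
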